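\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}\newcommand{\GG}{\mathbb G}\newcommand{\FF}{\mathbb F}
\newcommand{\ad}{\mathbf A}\newcommand{\OO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}\newcommand{\cC}{\mathcal C}\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}\newcommand{\cB}{\mathcal B}\newcommand{\cF}{\mathcal F}
\newcommand{\fp}{\mathfrak p}\newcommand{\fP}{\mathfrak P}\newcommand{\fk}{\mathfrak k}
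\newcommand{\fn}{\mathfrak n}\newcommand{\fr}{\mathfrak r}\newcommand{\fc}{\mathfrak c}
\newcommand{\N}{\mathrm N}\newcommand{\e}{\mathsf e}\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sha}{Sha}

\title{Secondary terms for translation-dilation orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Manin's conjecture, with a full polynomial in $\log B$ and a power-saving error term, for every smooth projective equivariant compactification of the $ax+b$ group over a number field. No splitness or normal crossings hypothesis is needed. The result holds for every big line bundle, and for translation-dilation groups of any dimension.
\end{abstract}

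\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A strong form of Manin's conjecture \cite{FMT,BM,Pey95} asks that the rational points of anticanonical height at most $B$, outside an exceptional set, number $BP(\log B)+O(B^{1-\delta})$ for a polynomial $P$ and some $\delta>0$. Harmonic analysis gives this for toric varieties \cite{BT,CT01} and for compactifications of vector groups \cite{CT02}. For one-sided compactifications of non-abelian solvable groups, the leading term has recently been found. The strong form has remained open even for the $ax+b$ group.

Let $F$ be a number field. Fix an $F$-torus $T$, a character $\alpha\colon T\to\GG_m$ defined over $F$, and integers $w_1,\dots,w_n\ge0$. The associated \emph{translation-dilation group} $G=\GG_a^n\rtimes T$ has the law
\begin{equation}\label{law}
(t,b)(t',b')=(tt',\,b+t\cdot b'),\qquad
t\cdot b=(\alpha(t)^{w_1}b_1,\dots,\alpha(t)^{w_n}b_n).
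\end{equation}
The $ax+b$ group is the case $T=\GG_m$, $\alpha=\mathrm{id}$, $n=w_1=1$. Let $X$ be a smooth projective $F$-variety of positive dimension containing $G$ as a dense open set, such that right multiplication extends to an action on $X$.

For a big line bundle $L$ on $X$, let $a_L$ be the least real number such that $a_LL+K_X$ lies in the effective cone. Let $b_L$ be the codimension of the smallest face containing that class. Call an adelic metric on $L$ \emph{H\"older} if it comes from an integral model at almost all places, is locally constant at the other finite places, and is H\"older continuous at the infinite places. This includes smooth metrics and the usual maximum-norm metrics.

\begin{theorem}\label{main}
Let $H$ be the height attached to a H\"older metric on a big line bundle $L$ on $X$. There exist $\delta>0$ and a real polynomial $P$ of degree exactly $b_L-1$ such that
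\begin{equation}\label{asymptotic}
\#\{g\in G(F):H(g)\le B\}=B^{a_L}P(\log B)+O(B^{a_L-\delta})\qquad(B\ge2).
\end{equation}
The series $\sum_{g\in G(F)}H(g)^{-s}$ continues meromorphically to $\Re s>a_L-\delta$, where its only pole is one of order $b_L$ at $s=a_L$.

If $L=-K_X$, then $a_L=1$, $b_L=\rank\Pic(X)$, and the leading coefficient of $P$ is Peyre's constant \eqref{peyre}.
\end{theorem}

\begin{remark}
The groups \eqref{law} include all connected commutative linear groups and all connected solvable linear groups with one-dimensional unipotent radical. In particular, they include every connected linear group of dimension at most two.
\end{remark}

\begin{remark}
The exponent $\delta$ must depend on $X$, even for the $ax+b$ group over $\QQ$ with smooth anticanonical heights; see Example~\ref{hirzebruch}. We do not optimize it.
\end{remark}

Tanimoto and Tschinkel \cite{TT} treated the $ax+b$ group over $\QQ$ under restrictions on the divisors of the two coordinates. Wang \cite[Theorem~1.1]{Wang} obtained the anticanonical leading term for all strictly split $X$ over $\QQ$, with relative error $O(1/\log B)$ for smoothly weighted counts. He left a power-saving expansion as an open problem. Takloo-Bighash, Tanimoto and Tschinkel \cite[Theorem~1]{TTT} have since obtained the anticanonical leading term for all connected solvable groups over number fields. Their theorem has no error term, and it assumes a normal crossings boundary unless the group is unipotent or a torus.

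Theorem~\ref{main} solves Wang's problem; the weighted version follows from \eqref{asymptotic} by partial summation. We do not obtain a power saving for all solvable groups. The commutativity of $\GG_a^n$ is used throughout, and the shape of the action in \eqref{law} is essential in \S\ref{SEC:global}.

The difficulty, identified in \cite{Wang}, comes from boundary divisors along which the local Fourier integrals do not cancel. Over $\QQ$, these lead to sums such as
\begin{equation}\label{model}
\sum_{m\asymp M}\ \sum_{k\asymp M}\ \sum_{\substack{r\bmod k\\ \phi(r)\equiv0\bmod k}}\e(mr/k),
\qquad \phi\in\ZZ[x].
\end{equation}
The nonzero frequencies can contribute to the lower coefficients of $P$, so bounding them is not enough.

We do not evaluate these contributions. Instead we view the normalized point count as a function of the vector $Y$ of all logarithmic heights, which ranges over a polyhedral cone. We prove that its \emph{derivative} in a direction $\eta$ is exponentially small whenever the coordinates of $Y$ in the support of $\eta$ are comparable to $|Y|$ (Corollary~\ref{derivative}). This remains true at the boundary of the cone. Integration by parts then continues the zeta function, and the secondary terms arise as boundary terms.

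The derivative estimate rests on a dichotomy. Each divisor without local cancellation carries a polynomial that describes its phase. If the polynomials of the relevant divisors agree and are defined over $F$, reciprocity turns the phase into a slowly varying weight. Otherwise, an inverse theorem for Weyl sums gives a power saving.

Several ingredients come from earlier work. The isolation of non-cancelling divisors, and the combination of reciprocity with Weyl sums, are from \cite{Wang}. The Poisson expansion is in the style of \cite{CT02,TT}. Counting with all heights at once is due to Peyre \cite{Pey21}, and is carried out in the interior of the cone in \cite{TTT}. Our volume computation parallels \cite{BT,CT10} and \cite[\S\S3,~7,~8]{TTT}, and transverse contacts at a fixed torus coordinate are also studied in \cite[\S9]{TTT}. The proof of Theorem~\ref{main} uses no result of \cite{Wang} or \cite{TTT}.

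\subsection{Conventions}
Let $\OO$ and $\ad$ be the integers and adeles of $F$, and let $F_\infty=F\otimes\RR$. Absolute values are normalized so that the product formula holds. The letter $\fp$ denotes a prime of $F$, of norm $q$, and $\N$ denotes the absolute norm. Put $\e(x)=e^{2\pi ix}$. Let $\psi=\prod_v\psi_v$ be the character of $\ad/F$ that is trivial on each $\OO_\fp$ and has $\psi_\infty(x)=\e(-\Tr x)$. Additive Haar measures are self-dual.

We write $|\cdot|$ for the maximum norm of a vector, and $\|x\|$ for the distance from $x\in\RR$ to $\ZZ$. Heights of algebraic numbers are multiplicative. Implied constants may depend on $F$, $G$, $X$, the metrics, and an arbitrarily small $\eps>0$. If $\alpha$ is trivial, we take all $w_i=0$.

\section{Background}\label{SEC:background}

\subsection{Geometry}
Since $G$ is affine, $D=X\setminus G$ is a divisor. Let $(D_j)_{j\in J}$ be its $F$-irreducible components. Choose a geometric component $D_j'$ of $D_j$, let $F_j$ be its field of definition, and put $E=\prod_jF_j$.

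Let $\widehat T$ be the geometric character lattice of $T$, and $\widehat T_F$ its Galois invariants. Since $G\cong T\times\mathbb A^n$ as a variety, there is an exact sequence
\begin{equation}\label{exact}
0\to\widehat T\xrightarrow{\ \dv\ }\operatorname{Div}_{\overline D}(\overline X)\to\Pic(\overline X)\to0.
\end{equation}
The middle term is the character lattice of $R_{E/F}\GG_m$. Thus $\dv$ is dual to a homomorphism $\Lambda\colon R_{E/F}\GG_m\to T$. With $u_j=\ord_{D_j}(\alpha)$, we have
\begin{equation}\label{alphaLambda}
\alpha(\Lambda(\nu))=\prod_j\N_{F_j/F}(\nu_j)^{u_j}.
\end{equation}
For $I\subseteq J$, let $I_+$, $I_0$, $I_-$ be the subsets on which $u_j$ is positive, zero, negative.

The dual of $\Pic(X)\otimes\RR$ is
\[
\cY=\{Y\in\RR^J:\dv(\chi)\cdot Y=0\text{ for all }\chi\in\widehat T_F\}.
\]
In particular, $u\cdot Y=0$ on $\cY$. Put $\varrho=\dim\cY$, and let $dY$ be the measure for which the dual lattice of $\Pic(X)$ has covolume one. The $D_j$ generate the effective cone, by Borel's fixed point theorem and Galois averaging (cf.\ \cite[Proposition~1.1]{TT}). The dual cone is therefore $\cC=\cY\cap\RR_{\ge0}^J$. The class of a complete intersection curve is a point of $\cC$ with all coordinates positive.

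For $Y\in\RR^J$, put $\iota(Y)=(e^{Y_j/[F_j:\QQ]})_j\in(E\otimes\RR)^\times$. A geometric character of $T$ with Galois average $\bar\chi$ takes the value $\exp(\dv(\bar\chi)\cdot Y/[F:\QQ])$ at $\Lambda(\iota(Y))$. Hence
\begin{equation}\label{scaling}
\Lambda(\iota(Y))=1\qquad(Y\in\cY),
\end{equation}
and $\Lambda(\iota(\RR^J))$ is a complement to the norm-one subgroup $T(\ad)^1$ of $T(\ad)$.

Put $\tilde b=t^{-1}\cdot b$, so that $(t,b)=(t,0)(1,\tilde b)$. If $\omega_T$ is an invariant top form on $T$, then $\omega=\omega_T\wedge d\tilde b$ is left-invariant. Write $-\dv(\omega)=\sum d_jD_j$. Left-invariant vector fields extend to $X$ and are tangent to $D$, so all $d_j\ge1$. Thus $-K_X$ is big.

\subsection{Heights}
Choose smooth adelic metrics on the bundles $\OO(D_j)$. For $g\in G(F_v)$, put
\[
h_v(g)=(-\log\|1_{D_j}(g)\|_v)_j\in\RR^J,
\]
and let $h=\sum_vh_v$ on $G(\ad)$. Represent $L$ by $\lambda\in\QQ^J$, taking $\lambda=d$ if $L=-K_X$. Since $\lambda$ is not in the span of $\dv(\widehat T_F)$, we may adjust the metrics at finitely many places so that
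\begin{equation}\label{normalize}
\dv(\chi)\cdot h_v(t,b)=-\log|\chi(t)|_v\quad(\chi\in\widehat T_F),
\qquad H=e^{\lambda\cdot h+\phi_H}\quad\text{on }G(F).
\end{equation}
Here $\phi_H$ is a function on $X(F_\infty)$, H\"older of some exponent $\gamma\in(0,1)$. The product formula gives $h(G(F))\subset\cY$.

Let $S$ be a finite set of places containing the infinite ones. We require that outside $S$ the fields $F_j$ are unramified over $\QQ$, all the data above have good reduction, and the metrics come from the model. We will enlarge $S$ finitely many times, in a way depending only on these data. Put $h_S=\sum_{v\in S}h_v$.

Unless otherwise specified, an ideal $\fk=(\fk_j)_j$ of $E$ is integral, has all $\fk_j\ne0$, and is prime to $S$. Write $\fk_\fp$ for its part above $\fp$, and put $h(\fk)=(\log\N\fk_j)_j$. Call a prime $\fP\mid\fp$ of some $F_j$ \emph{simple} if $\N\fP=q$. It gives an embedding $F_j\to F_\fp$, through which we write $\psi_\fp$ as $\psi_\fP$.

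We need three standard properties.
\begin{enumerate}
\item[(H1)] The function $h_v(gg')-h_v(g)$ extends smoothly to $X(F_v)\times G(F_v)$, because each $D_j$ is $G$-stable. So $h$ is right-invariant under a compact open subgroup of the finite adelic points. It changes by $O(1)$ under right translation by a compact set, and its left-invariant archimedean derivatives of positive order are bounded.
\item[(H2)] The entries of $h_v$ are bounded below, and nonnegative for $v\notin S$. Fix an affine embedding of $T$. The coordinates of $t$, $b$ and $\tilde b$ have poles only on $D$, so they are at most $C_ve^{C|h_v|}$ in absolute value, with $C_v=1$ for $v\notin S$.
\item[(H3)] For $\fp\notin S$, the intersection multiplicities of $g=(t,b)\in G(F_\fp)$ with the $D_j'$, at the primes of $F_j$ above $\fp$, define an ideal $\fk_\fp(g)$ of $E$. It is right $G(\OO_\fp)$-invariant, and
\[
h_\fp(g)=h(\fk_\fp(g)),\qquad t\in\Lambda(\fk_\fp(g))\,T(\OO_\fp).
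\]
Here $\Lambda$ is evaluated on a local generator. The second relation follows by taking valuations of all geometric characters of $T$.
\end{enumerate}
Let $T[\fk]$ be the set of $t\in T(F)$ that lie in $\Lambda(\fk_\fp)T(\OO_\fp)$ for all $\fp\notin S$. It is empty or a coset of $T(\OO_S)$.

\subsection{Peyre's constant}
Let $\tau_v=e^{-d\cdot h_v}|\omega|_v$ be the local Tamagawa measure. It is the integral against $|\omega_T|_v$ of the measures $\tau_{v,t}=e^{-d\cdot h_v}\,d\tilde b$ on the fibers $\{t\}\times F_v^n$. Write $\tau_S$, $\tau_{S,t}$ for the products over $v\in S$, and put $\tau_t=\prod_v\tau_{v,t}$.

An asterisk will denote the leading coefficient at $s=1$ of an $L$-function with its factors at $S$ removed. Put
\[
\tau=L^*(\Pic\overline X)\,\tau_S\prod_{\fp\notin S}\frac{\tau_\fp}{L_\fp(1,\Pic\overline X)},
\qquad \beta(X)=\#H^1(F,\Pic\overline X).
\]
For $\Xi\in C(X(F_\infty))$, let $\tau(\Xi)$ be the integral of $\Xi$ over the closure of $G(F)$ in $X(\ad)$. This closure is the Brauer--Manin set \cite{San}, so it is also the closure of $X(F)$. For $L=-K_X$, Peyre's constant is
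\begin{equation}\label{peyre}
\frac{\beta(X)\,\tau(e^{-\phi_H})}{(\varrho-1)!}\int_\cC e^{-d\cdot Y}\,dY.
\end{equation}

For $\fk$ supported above $\fp\notin S$, put
\[
m(\fk)=\frac{\tau_\fp\{g:\fk_\fp(g)=\fk\}}{\vol T(\OO_\fp)},
\qquad\text{where }\vol T(\OO_\fp)=L_\fp(1,\widehat T)^{-1}=1+O(q^{-1}).
\]
Extend $m$ to all ideals by $m(\fk)=\prod_\fp m(\fk_\fp)$.

\begin{lemma}\label{masses}
There exists $\delta_0\in(0,1/4]$ with the following properties.
\begin{enumerate}
\item We have $m((1))=1$, and $m(\fP)=q^{-1}+O(q^{-3/2})$ for simple $\fP\mid\fp$. The sum of $m(\fk)(\N\fk)^{\delta_0}$ over all other $\fk$ supported above $\fp$ is $O(q^{-3/2})$.
\item Uniformly in $\fk$, we have $\sum_{t\in T[\fk]}\int e^{\delta_0|h_S|}\,d\tau_{S,t}\ll1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The condition $\fk_\fp(g)=(1)$ means $g\in G(\OO_\fp)$. The Lang--Weil estimate gives the formula for $m(\fP)$. Since $D$ is reduced, it also shows that the set $\{\N\fk_\fp(g)\ge q^2\}$ has measure $O(q^{-2})$.

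On a log resolution of $(X,D)$, a local equation of $D$ becomes a unit times a monomial. Integrating there shows, for small $\delta_0$, that
\[
\int e^{\delta_0|h_S|}\,d\tau_S<\infty,\qquad \int(\N\fk_\fp(g))^{4\delta_0}\,d\tau_\fp\ll1,
\]
the latter uniformly in $\fp\notin S$ (see \cite[\S4]{CT10}). H\"older's inequality completes (1).

By (H1), the summand in (2) is at most a constant times its integral over a fixed small neighborhood of $t$ in $\prod_{v\in S}T(F_v)$. These neighborhoods may be taken disjoint, since $T(\OO_S)$ is discrete. This proves (2).
\end{proof}

\subsection{Fourier expansion}
For bounded, compactly supported $f$ on $\RR^J$, continuous $\Xi$ on $X(F_\infty)$, and $\xi\in F^n$, put
\begin{align*}
\cM(f,\Xi)&=\sum_{g\in G(F)}f(h(g))\,\Xi(g)\,e^{-d\cdot h(g)},\\
\cM_\xi(f,\Xi)&=\sum_{t\in T(F)}\int f(h(g))\,\Xi(g_\infty)\,\psi(\xi\cdot\tilde b)\,d\tau_t(g).
\end{align*}
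By (H2) and (H3), the function $f\circ h$ has compact support on $G(\ad)$. For smooth $f$ and $\Xi$, Poisson summation in $\tilde b$ gives
\begin{equation}\label{poisson}
\cM(f,\Xi)=\sum_{\xi\in\mathfrak L}\cM_\xi(f,\Xi).
\end{equation}
Here $\mathfrak L\subset\OO_S^n$ is a fixed lattice in $F_\infty^n$; the other frequencies vanish by (H1).

\begin{proposition}\label{volume}
Let $Y$ vary in $\cY$, and write $f_Y=f(\cdot-Y)$.
\begin{enumerate}
\item Let $f$ be the indicator of a fixed ball about $0$. Then $\cM(f_Y,1)$ and $\cM_0(f_Y,1)$ are $O(1)$. If the radius and $\min_jY_j$ are large enough, then $\cM(f_Y,1)\gg1$.
\item For fixed continuous $f$ and $\Xi$, we have $\cM_0(f_Y,\Xi)\to\beta(X)\tau(\Xi)\int_\cY f$ as $\min_jY_j\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $dt$ be the Haar measure on $T(\ad)$ that is $|\omega_T|_v$ at $v\in S$ and gives $T(\OO_\fp)$ mass one for $\fp\notin S$. For continuous $f$, put
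\[
\Psi_Y(t)=\sum_{t'\in T(F)}\int f_Y(h)\,\Xi\,d\tau_{t't},
\]
so that $\cM_0(f_Y,\Xi)=\Psi_Y(1)$. By \eqref{normalize}, the class of $h(t,b)$ modulo $\cY$ depends only on $t$, and identifies $T(\ad)/T(\ad)^1$ with $\RR^J/\cY$. Hence all $\Psi_Y$ are supported on one compact subset of $T(\ad)/T(F)$.

Let $\chi$ be a unitary character of $T(\ad)/T(F)$, trivial on $\Lambda(\iota(\RR^J))$ and on $T(\OO_\fp)$ for $\fp\notin S$. Then
\begin{equation}\label{coefficient}
\int\Psi_Y\chi\,dt=\sum_\fk m(\fk)\chi(\Lambda(\fk))\int f_Y(h(\fk)+h_S)\,\Xi\chi\,d\tau_S.
\end{equation}
By Lemma~\ref{masses}(1), $m$ is the Dirichlet convolution of $1/\N$ with an absolutely summable function. Consider the measure on $\RR^J$ with mass $\chi(\Lambda(\fk))/\N\fk$ at $h(\fk)$ for each $\fk$. It has bounded total variation on unit balls. By Hecke's estimates for ideal sums, its translates by $-Y$ converge vaguely as $\min_jY_j\to\infty$. The limit is $\zeta_E^*$ times Lebesgue measure if $\chi\circ\Lambda=1$, and zero otherwise.

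So \eqref{coefficient} is bounded, and by dominated convergence it tends to $c_\chi\int_{\RR^J}f$. Here $c_\chi=0$ unless $\chi\circ\Lambda=1$, in which case
\[
c_\chi=\zeta_E^*\int\Xi\chi\,d\tau_S\prod_{\fp\notin S}\frac{\tau_\fp(X(F_\fp))}{L_\fp(1,\Pic\overline X)}.
\]

By (H1), $|\Psi_Y(t)|$ is at most a constant times \eqref{coefficient}, taken with $\chi=1$, $\Xi=1$ and a larger nonnegative $f$. Thus the $\Psi_Y$ are uniformly bounded, and the same comparison makes them equicontinuous. We may multiply $f$ by any continuous function on $\RR^J/\cY$, so the limits of \eqref{coefficient} determine every uniform limit of the $\Psi_Y$. It follows that
\begin{equation}\label{limit}
\Psi_Y(1)\to\frac{\sum_\chi c_\chi}{\vol(T(\ad)^1/T(F))}\int_\cY f\,d'Y,
\end{equation}
where $d'Y$ is normalized by $\cY\cap\ZZ^J$.

It remains to compute the constant. The cohomology of \eqref{exact} gives $d'Y=\#H^1(F,\widehat T)\,dY$. Ono's theorem \cite{Ono} says that
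\[
\vol(T(\ad)^1/T(F))=L^*(\widehat T)\,\#H^1(F,\widehat T)/\#\Sha(T).
\]
Since $X$ is birational to $T\times\mathbb A^n$, the sequence \eqref{exact} is a flasque resolution. By the results of Voskresenskii and Colliot-Th\'el\`ene--Sansuc \cite[\S8]{CS}, the group $T(\ad)/T(F)\Lambda(\ad_E^\times)$ equals $(\prod_vT(F_v))/\overline{T(F)}$ and has order $\beta(X)/\#\Sha(T)$. Orthogonality of its characters gives
\[
\sum_\chi c_\chi=L^*(\widehat T)\,\beta(X)\,\tau(\Xi)/\#\Sha(T).
\]
Substituting in \eqref{limit} proves (2).

Finally, $\cM_0$ is obtained from $\cM$ by translating $g$ on the right by $(1,b')$ and averaging over a relatively compact fundamental domain for $\ad^n/F^n$. By (H1), the mass of a ball for either functional is at most a constant times the mass, for the other, of a ball with radius larger by $O(1)$. This gives (1).
\end{proof}

Say that $f\in C_c^\infty(\RR^J)$ is \emph{located at} $Y\in\cY$ if it is supported in the unit ball about $Y$. For such $f$, integration by parts in $\tilde b_\infty$, with (H1) and Proposition~\ref{volume}(1), gives
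\begin{equation}\label{decay}
\cM_\xi(f,\Xi)\ll_k(1+|\xi|)^{-k}\|f\|_{C^k}\|\Xi\|_{C^k}.
\end{equation}

\section{Flat divisors}\label{SEC:flat}

Fix $\xi\in\mathfrak L$. For each weight $w$, let $\ell_w=\sum_{i:w_i=w}\xi_ib_i$, a rational function on $X$. At a point with $\alpha(t)=a$, we have $\xi\cdot\tilde b=\sum_wa^{-w}\ell_w$. From now on $a$ denotes a scalar, not a function on $X$. The next definition extends the notion of a special divisor in \cite{Wang}.

\begin{definition}
Let $j\in J$ and $a\in F^\times$. If $u_j\ne0$, call $j$ \emph{flat} if there are $c_{j,w}\in F_j$, with $c_{j,w}=0$ whenever $wu_j\le0$, such that
\[
\ord_{D_j'}(\ell_w-c_{j,w})\ge wu_j\qquad\text{for all }w.
\]
This condition does not involve $a$, and it determines the polynomial $P_j(x)=\sum_wc_{j,w}x^w$.

If $u_j=0$, call $j$ \emph{flat at $a$} if $\sum_wa^{-w}\ell_w$ has no pole along $D_j$, and put $P_j=0$.

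A set $I$ of flat indices is \emph{aligned} if the $P_j$ with $j\in I_+$ all equal one polynomial $P_I\in F[x]$. When $I_+$ is empty, we take $P_I=0$.
\end{definition}

\begin{proposition}\label{notaligned}
If every $j\in J$ is flat at every $a$, and $J$ is aligned, then $\xi=0$.
\end{proposition}

\begin{proof}
Write $P_J(x)=\sum c_wx^w$. The function $\alpha^{-w}(\ell_w-c_w)$ is regular on $G$ and along $D_j$ for $j\in J_+$. For the other $j$, both $\ell_w$ and $c_w$ have order at least $wu_j$. So this function is regular on $X$, hence constant. This forces $\ell_w=0$.
\end{proof}

We next choose coordinates near a general point of $D_j'$. Take an affine open subset of $X_{F_j}$ that meets the boundary in a nonempty smooth open subset $V_j\subset D_j'$, cut out by one function $y$. Spread this chart out over the $S$-integers of $F_j$. By smoothness, its completion along $V_j$ is isomorphic to $\OO(V_j)[[y]]$. We obtain Laurent expansions
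\[
b_i=\sum_kb_{i,k}y^k,\qquad \ell_w=\sum_k\ell_{w,k}y^k.
\]

Let $x$ be the coordinate on $\GG_m$. Consider the $F_j$-space of functions on $V_j\times\GG_m$ spanned by $1$ and the finitely many nonzero $b_{i,k}x^k$ with $k<w_iu_j$. Fix a basis
\begin{equation}\label{basis}
1,\ g_1,\ \dots,\ g_r
\end{equation}
whose members are homogeneous in $x$. Enlarge $S$ so that the basis is $S$-integral and the spanning functions have $S$-integral coordinates. None of these choices involves $\xi$.

If $j\in J_+$ is flat and $w\ge1$, then $c_{j,w}=\ell_{w,0}$. Hence the coefficients of $P_j$ are $S$-integers of height $(2+|\xi|)^{O(1)}$.

If $j\in J_0$, then flatness at $a$ means that $\sum_wa^{-w}\ell_{w,k}=0$ for all $k<0$. These are polynomial equations in $a^{-1}$, with coefficients linear in $\xi$. Therefore
\begin{equation}\label{exceptional}
j\in J_0\text{ is flat at all }a,\text{ or only at certain }a\text{ of height }(2+|\xi|)^{O(1)}.
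\end{equation}

\section{Non-archimedean estimates}\label{SEC:local}

\begin{lemma}\label{weil}
For $S$ large enough, the following holds. Let $\fP$ be a simple prime of $F_j$. Let $\phi$ be an $\FF_q$-linear combination of the reductions of \eqref{basis} in which some $g_i$ occurs. Then $d\phi$ vanishes on a proportion $O(q^{-1})$ of $(V_j\times\GG_m)(\FF_q)$. For every nontrivial additive character of $\FF_q$, the mean of its values at $\phi$ is $O(q^{-1/2})$.
\end{lemma}

\begin{proof}
The variety $V_j\times\GG_m$ is geometrically integral, so $dg_1,\dots,dg_r$ are linearly independent over $\overline F$. Both facts persist modulo almost all primes. Thus $d\phi$ vanishes on a proper closed subset of bounded degree, which gives the first claim.

On a fixed smooth compactification, the nonconstant function $\phi$ has a pole of bounded order. We may assume that the residue characteristic exceeds this order. The associated Artin--Schreier sheaf is then geometrically nontrivial, so its top compactly supported cohomology vanishes. Deligne's theorem \cite{Del} bounds the weights on $H^i_c$ by $i$. Katz \cite{Katz} bounds the sum of the Betti numbers in terms of the number of variables and the number and degrees of the polynomials involved. The trace formula gives the second claim.
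\end{proof}

Let $\fk$ be supported above $\fp\notin S$. For $t\in\Lambda(\fk)T(\OO_\fp)$ and $a=\alpha(t)$, put
\[
\cI(\fk;a)=\int_{\fk_\fp(g)=\fk}\psi_\fp(\xi\cdot\tilde b)\,d\tau_{\fp,t}(g).
\]
Right multiplication by $T(\OO_\fp)$ fixes $b$ and $\fk_\fp(g)$. Averaging over it, with the scalar $a$ held fixed, gives
\begin{equation}\label{frozen}
\cI(\fk;a)=\frac1{\vol T(\OO_\fp)}\int_{\fk_\fp(g)=\fk}\psi_\fp\Big(\sum_wa^{-w}\ell_w(g)\Big)\,d\tau_\fp(g).
\end{equation}
So the integral depends on $t$ only through $a$. We have $|\cI(\fk;a)|\le m(\fk)$ and $\cI((1);a)=1$. By (H2), it is unchanged when $a$ is multiplied by a unit congruent to $1$ modulo a suitable power of $\fp$, of norm $(\N\fk)^{O(1)}$.

\begin{lemma}\label{local}
Let $j\in J$ and $a\in F^\times$. Let $\fP$ run over the simple primes of $F_j$ for which $\cI(\fP;a)$ is defined.
\begin{enumerate}
\item If $j$ is flat at $a$, then $\cI(\fP;a)=q^{-1}\psi_\fP(P_j(1/a))+O(q^{-3/2})$.
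\item Otherwise, there is $\Delta\in F_j^\times$ such that $\cI(\fP;a)\ll q^{-3/2}$ whenever $v_\fP(\Delta)=0$. The height of $\Delta$ is polynomially bounded in $2+|\xi|$ and the height of $a$. If $u_j\ne0$, then $\Delta$ does not depend on $a$.
\end{enumerate}
The implied constants are independent of $\xi$ and $a$.
\end{lemma}

\begin{proof}
Points reducing outside $V_j$ contribute $O(q^{-2})$ to \eqref{frozen}. Fix a uniformizer $\varpi$. The remaining points are parametrized by $(z,x)\in V_j(\OO_\fp)\times\OO_\fp^\times$, with $y=\varpi x$. The coordinates $(z,y)$ are compatible with reduction modulo every power of $\fp$, so they preserve measure. Write $a=\varpi^{u_j}\theta$, where $\theta$ is a unit. Modulo $\OO_\fp$, the phase is the finite sum
\[
\sum_{k\ge1}\varpi^{-k}\phi_k,\qquad
\phi_k=\sum_w\theta^{-w}\ell_{w,\,wu_j-k}(z)\,x^{wu_j-k}.
\]
Up to $O(q^{-3/2})$, the integral is $q^{-1}$ times the mean of $\psi_\fp$ at this phase. If $j$ is flat, the phase equals $P_j(1/a)$. This proves (1).

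Suppose that $j$ is not flat. If $u_j\ne0$, different weights contribute different powers of $x$ to $\phi_k$. So some $\phi_k$ is nonconstant, and each of its coordinates on the $g_i$ is a power of $\theta$ times a fixed linear form in $\xi$. If $u_j=0$, then $\theta=a$ and some $\phi_k$ is nonzero. It is nonconstant because of the factor $x^{-k}$, and its coordinates are fixed linear forms in $(a^{-w_i}\xi_i)_i$.

In both cases, take the largest $k$ for which $\phi_k$ is nonconstant. Let $\Delta$ be a nonzero value of one of the linear forms just described. If $v_\fP(\Delta)=0$, then Lemma~\ref{weil} applies to the reduction of $\phi_k$. For $k=1$, it bounds the mean by $O(q^{-1/2})$. For $k\ge2$, average first over each residue class of $(z,x)$ modulo $\fp^{k-1}$. On such a class, the other terms of the phase are constant modulo $\OO_\fp$, and $\phi_k$ is affine modulo $\fp^k$. The average vanishes unless $d\phi_k\equiv0\bmod\fp$. The mean is therefore $O(q^{-1})$.
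\end{proof}

Factoring the integral that defines $\cM_\xi$, we obtain
\begin{equation}\label{expansion}
\cM_\xi(f,\Xi)=\sum_\fk\sum_{t\in T[\fk]}W(t,h(\fk))\prod_{\fp\notin S}\cI(\fk_\fp;\alpha(t)),
\end{equation}
where
\begin{equation}\label{W}
W(t,y)=\int f(y+h_S(g))\,\Xi(g_\infty)\prod_{v\in S}\psi_v(\xi\cdot\tilde b_v)\,d\tau_{S,t}(g).
\end{equation}

\section{Global cancellation}\label{SEC:global}

We need the inverse form of Weyl's inequality on boxes with unequal sides. It is known (cf.\ \cite{Tao}); we recall how it follows from the one-variable case.

\begin{lemma}\label{weyl}
For given $s$ and degree bound, there is a constant $C$ with the following property. Let $0<\rho<1/2$ and $M_1,\dots,M_s\ge\rho^{-C}$. Let $\phi=\sum_{\mathbf i}\phi_{\mathbf i}x^{\mathbf i}$ be a real polynomial in $s$ variables. Suppose that
\[
\Big|\sum_{x\in\mathcal P}\e(\phi(x))\Big|\ge\rho M_1\cdots M_s
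\]
for some product of integer arithmetic progressions $\mathcal P\subset\prod[-M_l,M_l]$. Then there is an integer $1\le r\le\rho^{-C}$ such that
\[
\|r\phi_{\mathbf i}\|\le\rho^{-C}M_1^{-i_1}\cdots M_s^{-i_s}\qquad(\mathbf i\ne0).
\]
\end{lemma}

\begin{proof}
We use two facts about a polynomial $\sum\phi_ix^i$ on $\{1,\dots,M\}$, where $M$ exceeds a large power of $1/\rho$ \cite[Proposition~4.3 and Lemma~4.5]{GT}.
\begin{enumerate}
\item[(i)] If the mean of $\e(\phi)$ has modulus at least $\rho$, then $\|r\phi_i\|\le\rho^{-O(1)}M^{-i}$ for all $i\ge1$, for some $1\le r\le\rho^{-O(1)}$.
\item[(ii)] If $\|\phi(x)\|\le\sigma\le\rho/4$ for at least $\rho M$ values of $x$, then $\|r\phi_i\|\le\sigma\rho^{-O(1)}M^{-i}$ for all $i\ge1$, for some such $r$.
\end{enumerate}
Evaluating at one of the given $x$ shows that (ii) also holds for $i=0$.

The progressions have lengths $\gg\rho M_l$, and hence steps $\ll1/\rho$. After an affine substitution we may therefore assume that $\mathcal P=\prod\{1,\dots,M_l\}$. To undo the substitution, multiply $r$ by a bounded power of the steps.

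Apply (i) in $x_1$ and pigeonhole $r$. For a proportion $\rho^{O(1)}$ of $(x_2,\dots,x_s)$, the coefficient of $x_1^i$ in $r\phi$ is within $\rho^{-O(1)}M_1^{-i}$ of an integer, for each $i\ge1$. Now apply (ii) in $x_2,\dots,x_s$ in turn, pigeonholing at each stage. This handles all monomials containing $x_1$. Repeat with the other variables, and multiply the resulting integers $r$.
\end{proof}

\begin{proposition}\label{key}
There are constants $A>1$ and $c>0$ with the following property. Let $R\ge2$, $Y\in\cY$, $\xi\in\mathfrak L$ and $\emptyset\ne I\subseteq J$ satisfy
\[
|\xi|\le R,\qquad e^{Y_j}\le R\quad(j\notin I),\qquad e^{Y_j}\ge R^A\quad(j\in I).
\]
Let $f$ be located at $Y$, and let $\Xi$ be smooth. Assume one of the following:
\begin{enumerate}
\item[(a)] $f=\partial_\eta f_0$, where $f_0$ is located at $Y$ and $\eta\in\cY$ is supported on $I$;
\item[(b)] $I=J$ and $\xi\ne0$.
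\end{enumerate}
Then $\cM_\xi(f,\Xi)\ll R^{-c}e^{\eps|Y|}\|f\|_{C^1}\|\Xi\|_{C^1}$.
\end{proposition}

\begin{proof}
Normalize the two norms to be $1$. We may assume that all $Y_j\ge-O(1)$, since otherwise $\cM_\xi=0$. Throughout, the exponents written $O(1)$ do not depend on $A$.

In \eqref{expansion}, write $a=\alpha(t)$. By (H2), only elements $a$ of height $e^{O(|Y|)}$ occur, and $\fk$ involves only primes with $q\ll e^{|Y|}$. We will use
\begin{equation}\label{mertens}
\prod_{q\ll e^{|Y|}}(1+O(q^{-1}))\ll(2+|Y|)^{O(1)}.
\end{equation}

\emph{Step 1: Removing indices that are not flat.}
Fix $j\in I$, and consider the terms for which $j$ is not flat at $a$. Write $\fk=\fk'\mathfrak m$, where $\mathfrak m$ is the product of those $\fk_\fp$ that are simple primes of $F_j$. On the support of the integrand,
\[
1\ll e^{-\delta_0Y_j}\big(\N\mathfrak m\cdot\N\fk'_j\cdot e^{|h_S|}\big)^{\delta_0}.
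\]
Insert this factor and take absolute values.

For fixed $\fk'$, the number $\Delta$ of Lemma~\ref{local}(2) takes $(2+|Y|)^{O(1)}$ values. Indeed, it is constant if $u_j\ne0$, and if $u_j=0$ then $\fk'$ determines $a$ up to an $S$-unit. Each value has height $e^{O(|Y|)}$. For each value, the sum over $t$ is bounded by Lemma~\ref{masses}(2), and the sum over $\mathfrak m$ is then
\[
\ll\prod_\fP\big(1+O(q^{-5/4})\big)\prod_{v_\fP(\Delta)\ne0}\big(1+O(q^{-3/4})\big)\ll e^{\eps|Y|}.
\]
The remaining sum $\sum m(\fk')(\N\fk_j')^{\delta_0}$ is bounded by Lemma~\ref{masses}(1) and \eqref{mertens}. These terms therefore contribute $O(e^{-\delta_0Y_j+\eps|Y|})$.

So we may restrict to $a\in\cF$, the set of $a\in F^\times$ at which every $j\in I$ is flat. We may assume that $\cF$ is nonempty.

\emph{Step 2: Truncation.}
For a simple prime $\fP$ of $F_j$ with $j\in I$, put
\[
\cI'(\fP;a)=\cI(\fP;a)-q^{-1}\psi_\fP(P_j(1/a)).
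\]
This is $O(q^{-3/2})$ for $a\in\cF$, by Lemma~\ref{local}(1). For all other local ideals put $\cI'=\cI$. Expanding the product in \eqref{expansion}, our sum becomes
\begin{equation}\label{rn}
\sum_{\fr,\fn}\frac1{\N\fn}\sum_{\substack{t\in T[\fr\fn]\\ a\in\cF}}
W(t,h(\fr\fn))\,\Omega(\fn,a)\prod_\fp\cI'(\fr_\fp;a),
\end{equation}
where
\[
\Omega(\fn,a)=\prod_{j\in I_+}\prod_{\fP\mid\fn_j}\psi_\fP(P_j(1/a)).
\]
Here $\fr$ and $\fn$ are ideals of $E$ such that $\fn_j=(1)$ for $j\notin I$, and $\N_{E/F}\fn$ is squarefree and prime to $\N_{E/F}\fr$.

Restrict \eqref{rn} to $\prod_{j\in I}\N\fr_j\le R$. In \eqref{W}, insert a fixed smooth cutoff evaluated at $h_S/\log R$, equal to $1$ for $|h_S|\le\log R$ and to $0$ for $|h_S|\ge2\log R$. Call the result $W^\flat$. On the discarded part,
\[
1\le R^{-\delta_0}\Big(e^{|h_S|}\prod_{j\in I}\N\fr_j\Big)^{\delta_0}.
\]
By Lemma~\ref{masses} and \eqref{mertens}, that part is $O(R^{-\delta_0}(2+|Y|)^{O(1)})$.

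For $j\notin I$ we automatically have $\N\fr_j\ll R$. So there remain $R^{O(1)}$ ideals $\fr$, each of norm $R^{O(1)}$, and
\begin{equation}\label{sizes}
e^{Y_j}R^{-O(1)}\le\N\fn_j\ll e^{Y_j}\qquad(j\in I).
\end{equation}

By (H2), the coordinates of $t$ and $\tilde b$ are at most $R^{O(1)}$ at the places of $S$, wherever the integrand of $W^\flat$ is nonzero. Varying $t$ with $b$ fixed is a right translation, so (H1) applies. It follows that $W^\flat$ is invariant under a congruence subgroup of level $R^{O(1)}$ at the finite places of $S$. Moreover, $W^\flat$ and its first derivatives, in $y$ and along invariant vector fields on $T(F_\infty)$, are $\ll R^{O(1)}$.

If $I\not\subseteq J_0$, then by \eqref{alphaLambda} and \eqref{sizes} the height of $a$ exceeds any fixed power of $R$ once $A$ is large. By \eqref{exceptional}, the truncated sum is then empty unless $\cF=F^\times$. We may thus assume that
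\begin{equation}\label{alternative}
I\subseteq J_0\qquad\text{or}\qquad\cF=F^\times.
\end{equation}
In case (b) the second alternative holds, since $J=J_0$ forces $\alpha=1$, and then all weights are zero. Proposition~\ref{notaligned} shows that $I$ is not aligned in case (b).

\emph{Step 3: Passing to lattice points.}
We may assume that the ideal classes of each $F_j$ have integral representatives $\fc_j$ supported above $S$. By Dirichlet's unit theorem, there is a smooth, nonnegative, compactly supported function $\Upsilon_j$ on $(F_j\otimes\RR)^\times/\RR_{>0}$ whose translates by units sum to $1$. For $j\in I$, write $\fn_j\fc_j=(\nu_j)$, and sum over $\fc_j$ and $\nu_j$ with weight $\Upsilon_j(\nu_j)$. Put $\nu_j=1$ for $j\notin I$. Then
\[
t=t_0\Lambda(\nu),\qquad t_0\in T[\fr].
\]

Let $M_j=e^{Y_j/[F_j:\QQ]}$ and $M=\min_{j\in I}M_j$, so that $M\ge R^{A/[E:\QQ]}$. By \eqref{sizes}, all conjugates of $\nu_j/M_j$ have absolute value between $R^{-O(1)}$ and $O(1)$. This also holds for $j\notin I$. By \eqref{scaling}, the archimedean coordinates of $\Lambda(\nu)^{\pm1}$ are at most $R^{O(1)}$. At the finite places of $S$ they are bounded. Hence $t_0$ has height $R^{O(1)}$, and it has $R^{O(1)}$ possible values.

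Fix $\fr$, $\fc$ and $t_0$. By \eqref{alternative}, the condition $a\in\cF$ no longer involves $\nu$. In integral bases, $(\nu_j)_{j\in I}$ lies in a box $\cB=\prod_{j\in I}\cB_j$, where $\cB_j$ has sides $\asymp M_j$. Let $S'$ consist of $S$ and the primes below $\fr$. The conditions on $\nu$ above $S'$, the factors $\cI'$, and the dependence of $W^\flat$ on the finite places are all periodic modulo an integer $m_0\le R^{O(1)}$. Fix an admissible class $\nu^0$ modulo $m_0$.

We are left with $R^{O(1)}$ sums
\begin{equation}\label{Sigma}
\Sigma=\frac1{\vol\cB}\sideset{}{^*}\sum_{\nu\equiv\nu^0\bmod m_0}\Phi(\nu)\,\Omega(\fn,a).
\end{equation}
The star means that $\prod_j\N_{F_j/F}\nu_j$ is squarefree outside $S$. The function $\Phi$ is a constant multiple of
\begin{equation}\label{Phi}
W^\flat\big(t_0\Lambda(\nu),\,y^0+(\log|\N\nu_j|)_j\big)\prod_{j\in I}\frac{\Upsilon_j(\nu_j)}{|\N\nu_j|},
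\end{equation}
where $y^0$ is constant and the finite components of the first argument are frozen. Thus $\Phi$ is a smooth function of real variables supported in $\cB$. After rescaling $\cB$ to a unit cube, its $C^1$ norm is $\ll R^{O(1)}$.

It suffices to prove that
\begin{equation}\label{goal}
\Sigma\ll R^{O(1)}M^{-c'}e^{\eps|Y|}
\end{equation}
for some $c'>0$ independent of $A$. We then take $A$ large.

\emph{Step 4: A sieve.}
Let $I'\subseteq I$, let $\cB'=\prod_{j\in I'}\cB_j$, and put $\mathsf N=\prod_{j\in I'}\N_{F_j/F}\nu_j$. Let $\mathfrak q$ be an ideal of $F$, prime to $S$, of norm $e^{O(|Y|)}$. The condition that $\mathsf N$ be squarefree outside $S$ and prime to $\mathfrak q$ has indicator
\[
\sum_{\mathfrak d^2\mid\mathsf N}\mu(\mathfrak d)\sum_{\mathfrak e\mid(\mathsf N,\mathfrak q)}\mu(\mathfrak e),
\]
where $\mathfrak d$ is prime to $S$.

The ideal $(\mathsf N)$ has norm $\ll\vol\cB'$. By the divisor bound, it arises from $O(e^{\eps|Y|})$ points of $\cB'$ at which all $\Upsilon_j$ are nonzero. So a given ideal $\mathfrak g$ divides $\mathsf N$ at $O(e^{\eps|Y|}\vol\cB'/\N\mathfrak g)$ such points. Consequently, for $Z\ge2$, truncating the indicator to $\N\mathfrak d,\N\mathfrak e\le Z$ introduces an error whose absolute values sum to $O(e^{\eps|Y|}Z^{-1}\vol\cB')$ over these points. The truncated indicator is a signed sum of $Z^{O(1)}$ indicators of residue classes, to moduli at most $Z^3$.

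\emph{Step 5: The aligned case.}
Suppose that $I$ is aligned. Then hypothesis (a) holds. If $\fp\notin S'$ lies below no $\fn_j$ with $j\in I_+$, then $v_\fp(a)\le0$, so $P_I(1/a)\in\OO_\fp$. Since $\psi$ is trivial on $F$,
\[
\Omega(\fn,a)=\prod_{v\in S'}\psi_v(-P_I(1/a)).
\]
The finite factors are periodic in $\nu$ to a modulus $R^{O(1)}$, so we may freeze them by enlarging $m_0$. Multiply $\Phi$ by the infinite factors, and call the result $\Phi_1$. It satisfies the same kind of $C^1$ bound.

Apply Step~4 with $I'=I$ and $\mathfrak q=(1)$, taking $Z$ to be a small power of $M$. The sum of $\Phi_1$ over each resulting residue class is a constant times $\int\Phi_1$, with error $O((RZ)^{O(1)}M^{-1}\vol\cB)$.

We claim that $\int\Phi_1=0$. As $\eta$ is supported on $I$, the flow $\nu\mapsto\iota(x\eta)\nu$, $x\in\RR$, acts on our variables. It preserves $\Upsilon_j$ and the measures $d\nu_j/|\N\nu_j|$. By \eqref{scaling} it fixes $\Lambda(\nu)$, and hence $a$. It translates the second argument of $W^\flat$ in \eqref{Phi} by $x\eta$. Since $f=\partial_\eta f_0$, the integral of $\Phi_1$ is the derivative along this flow of the corresponding integral for $f_0$. That integral is constant in $x$, which proves the claim.

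Thus $\Sigma\ll R^{O(1)}(e^{\eps|Y|}Z^{-1}+Z^{O(1)}M^{-1})$, and \eqref{goal} follows.

\emph{Step 6: The non-aligned case.}
Now $I_+\ne\emptyset$. Since $u\cdot Y=0$,
\begin{equation}\label{balance}
\sum_{j\in I_+}u_jY_j=\sum_{j\in I_-}|u_j|Y_j+O(\log R).
\end{equation}
So $I_-\ne\emptyset$ for large $A$. Fix admissible values of $\nu_j$ for $j\in I\setminus I_-$. Let $x\in\ZZ^s$ be the vector of coordinates of $(\nu_j)_{j\in I_-}$. By \eqref{alphaLambda},
\[
a=\frac{a_0\mathsf n}{Q(x)},\qquad a_0=\alpha(t_0),\quad
\mathsf n=\prod_{j\in I_+}\N_{F_j/F}(\nu_j)^{u_j},\quad
Q(x)=\prod_{j\in I_-}\N_{F_j/F}(\nu_j)^{|u_j|}.
\]

The primes $\fP\mid\fn_j$, $j\in I_+$, are simple and lie over distinct primes of $F$. The number $a_0$ is a unit at all of them. For each weight $w\ge1$, the Chinese remainder theorem gives $\theta_w\in F$, integral at all other finite places, such that $\theta_w-c_{j,w}(a_0\mathsf n)^{-w}$ is integral at each such $\fP$. Then
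\begin{equation}\label{congruence}
\mathsf n^w\theta_w\in\OO,\qquad \mathsf n^w\theta_w\equiv c_{j,w}a_0^{-w}\pmod\fP.
\end{equation}
Since $Q(x)\in\OO$, reciprocity gives
\[
\Omega(\fn,a)=\e(\phi(x)),\qquad\phi(x)=\sum_{w\ge1}\Tr_{F/\QQ}\big(\theta_wQ(x)^w\big).
\]

Let $\cB'=\prod_{j\in I_-}\cB_j$ and $\rho=M^{-c_1}$, where $c_1>0$ is small. We claim that
\begin{equation}\label{minor}
\Big|\sum_{x\in\mathcal P}\e(\phi(x))\Big|\le\rho\vol\cB'
\end{equation}
for every product of progressions $\mathcal P\subset\cB'$.

Suppose not, and put $U=\exp(\sum_{j\in I_-}|u_j|Y_j/[F:\QQ])$. The polynomials $Q^w$ are homogeneous of distinct degrees, and every monomial of $Q^w$ has maximum $\asymp U^w$ on $\cB'$. Lemma~\ref{weyl} gives $1\le r\le\rho^{-O(1)}$ such that
\[
\|r\Tr(\theta_w\zeta)\|\le\rho^{-O(1)}U^{-w}
\]
for every coefficient $\zeta\in F$ of $Q^w$.

These coefficients span $F$ over $\QQ$. Indeed, their span contains the values of $Q^w$ on $\QQ^s$. Those values include all $k$th powers in $F$ for some $k\ge1$, and taking finite differences shows that $k$th powers span $F$. Pass to a basis dual under the trace, and multiply $r$ by a fixed integer. We obtain
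\[
r\theta_w\in\OO+\vartheta_w,
\]
where $\vartheta_w\in F$ has all conjugates at most $\rho^{-O(1)}U^{-w}$.

By \eqref{balance}, the conjugates of $\mathsf n$ are at most $UR^{O(1)}$. So $z_w=\mathsf n^w\vartheta_w$ is an element of $\OO$ of height $(R/\rho)^{O(1)}$. By \eqref{congruence}, for each $j\in I_+$ the number
\[
a_0^wz_w-rc_{j,w}\in F_j
\]
has positive valuation at every prime factor of the squarefree ideal $\fn_j$. Its height is $(R/\rho)^{O(1)}$, whereas $\N\fn_j\ge MR^{-O(1)}$. If $c_1$ is small and $A$ is large, the number must be zero. Then $c_{j,w}=a_0^wz_w/r$ lies in $F$ and does not depend on $j\in I_+$. This says that $I$ is aligned, a contradiction. So \eqref{minor} holds.

Finally, apply Step~4 with $I'=I_-$ and $\mathfrak q=\prod_{j\in I\setminus I_-}\N_{F_j/F}\fn_j$. Cut $\cB'$ into boxes of relative side $\rho^{1/(s+1)}$. On each box, approximate $\Phi$ by a constant and use \eqref{minor} in every residue class. Summing trivially over the fixed variables gives
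\[
\Sigma\ll R^{O(1)}\big(e^{\eps|Y|}Z^{-1}+Z^{O(1)}\rho^{1/(s+1)}\big).
\]
Taking $Z$ to be a small power of $M$ proves \eqref{goal}.
\end{proof}

\begin{corollary}\label{derivative}
Let $\kappa>0$ and $0\ne\eta\in\cY$. There exist $\delta>0$ and $k\ge1$ such that, for $f$ located at $Y$ and $\Xi\in C^\gamma(X(F_\infty))$, the following quantities are $O_{\kappa,\eta}(e^{-\delta|Y|}\|f\|_{C^k}\|\Xi\|_{C^\gamma})$:
\begin{enumerate}
\item[(a)] $\cM(\partial_\eta f,\Xi)$, provided that $Y_j\ge\kappa|Y|$ whenever $\eta_j\ne0$;
\item[(b)] $\cM(f,\Xi)-\cM_0(f,\Xi)$, provided that $Y_j\ge\kappa|Y|$ for all $j$.
\end{enumerate}
\end{corollary}

\begin{proof}
We may assume that $|Y|$ is large. One of the disjoint intervals
\[
(\kappa|Y|A^{-i-1},\ \kappa|Y|A^{-i}),\qquad0\le i\le\#J,
\]
contains no $Y_j$. Let $\log R$ be its left endpoint, and put $I=\{j:e^{Y_j}\ge R^A\}$. Then $\log R\asymp|Y|$. The set $I$ contains the support of $\eta$ in case (a), and equals $J$ in case (b).

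For smooth $\Xi$, use \eqref{poisson}. Apply Proposition~\ref{key} when $|\xi|\le R^{c_2}$, where $c_2>0$ is small, and \eqref{decay} otherwise. This proves the bounds with $\|\Xi\|_{C^k}$ in place of $\|\Xi\|_{C^\gamma}$.

In general, mollify $\Xi$ at scale $\sigma$. The mollification has $C^k$ norm $O(\sigma^{-k}\|\Xi\|_{C^\gamma})$ and differs from $\Xi$ by $O(\sigma^\gamma\|\Xi\|_{C^\gamma})$. Bound the contribution of the difference by Proposition~\ref{volume}(1), and take $\sigma$ to be a small power of $e^{-|Y|}$.
\end{proof}

\section{Final deductions}\label{SEC:final}

For $z\in\CC^J$ and $\Xi\in C^\gamma(X(F_\infty))$, put
\[
\mathsf Z(z,\Xi)=\sum_{g\in G(F)}\Xi(g)\,e^{-(d+z)\cdot h(g)}.
\]
By (H2), $h(G(F))$ lies in a translate of $\cC$. So by Proposition~\ref{volume}(1), the series converges absolutely when $\Re z$ is positive on $\cC\setminus\{0\}$. Triangulate $\cC$ into simplicial cones $\sigma$, with generators $\eta_{\sigma,1},\dots,\eta_{\sigma,\varrho}$.

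\begin{proposition}\label{continuation}
There exists $\delta>0$ such that
\[
\mathsf Z(z,\Xi)=\sum_\sigma\frac{\mathsf Z_\sigma(z,\Xi)}{\prod_i(z\cdot\eta_{\sigma,i})},
\]
where $\mathsf Z_\sigma$ is linear in $\Xi$ and holomorphic on the region where all $\Re(z\cdot\eta_{\sigma,i})>-\delta$. For bounded $\Re z$ in this region, $\mathsf Z_\sigma(z,\Xi)\ll(2+|z|)^{O(1)}\|\Xi\|_{C^\gamma}$.
\end{proposition}

\begin{proof}
Choose $\varphi$ located at $0$ with $\int_\cY\varphi=1$. Put $\varphi_z(y)=\varphi(y)e^{-z\cdot y}$ and
\[
\mathsf c_{z,\Xi}(Y)=\cM(\varphi_z(\cdot-Y),\Xi).
\]
This function is smooth in $Y$ and entire in $z$. It is supported in a fixed translate $Y^0+\cC$. In the region of convergence,
\begin{equation}\label{laplace}
\mathsf Z(z,\Xi)=\int_\cY\mathsf c_{z,\Xi}(Y)e^{-z\cdot Y}\,dY.
\end{equation}

Fix $\sigma$, and write $\eta_i=\eta_{\sigma,i}$, $z_i=z\cdot\eta_i$ and $\mathsf c(x)=\mathsf c_{z,\Xi}(Y^0+\sum x_i\eta_i)$. Up to a constant multiple of $e^{-z\cdot Y^0}$, the contribution of $Y^0+\sigma$ to \eqref{laplace} is
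\[
\int_{\RR_{\ge0}^\varrho}\mathsf c(x)e^{-\sum z_ix_i}\,dx
=\frac1{z_1\cdots z_\varrho}\sum_{K\subseteq\{1,\dots,\varrho\}}\int_{\RR_{\ge0}^K}(\partial_K\mathsf c)(x)\,e^{-\sum z_ix_i}\,dx.
\]
We have integrated by parts once in each variable. On the right, $\partial_K=\prod_{i\in K}\partial/\partial x_i$, and $x_i=0$ for $i\notin K$.

Let $x\in\RR_{\ge0}^K$ be large, with largest coordinate $x_i$. Then $i\in K$. All generators have nonnegative entries, so $Y=Y^0+\sum x_l\eta_l$ satisfies $Y_j\gg|Y|$ for every $j$ in the support of $\eta_i$. Apply Corollary~\ref{derivative}(a) in the direction $\eta_i$, with the other derivatives absorbed into the test function. This gives
\[
(\partial_K\mathsf c)(x)\ll(2+|z|)^{O(1)}\|\Xi\|_{C^\gamma}\,e^{-2\delta\sum x_l}
\]
for some $\delta>0$. For bounded $x$, the same bound follows from Proposition~\ref{volume}(1). The integrals on the right therefore converge, with the required bound, when all $\Re z_i>-\delta$.
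\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $\Xi_s=e^{-s\phi_H}$. This is an entire $C^\gamma$-valued function of $s$, of norm $O(1+|s|)$ in vertical strips. By \eqref{normalize},
\[
\mathsf Z_H(s):=\sum_{g\in G(F)}H(g)^{-s}=\mathsf Z(s\lambda-d,\Xi_s).
\]
Both $\lambda$ and $d$ are positive on $\cC\setminus\{0\}$, so $a_L>0$. The form $a_L\lambda-d$ is nonnegative on $\cC$. By duality, its zero set in $\cC$ is a face $\cC_L$ of dimension $b_L$. We have
\[
(s\lambda-d)\cdot\eta=(s-a_L)\,\lambda\cdot\eta+(a_L\lambda-d)\cdot\eta,
\]
and each $\sigma$ has at most $b_L$ generators in $\cC_L$. Proposition~\ref{continuation} therefore continues $\mathsf Z_H$ to a half-plane $\Re s\ge a_L-\delta_1>0$ with $\delta_1>0$. There it has polynomial growth in vertical strips, and no singularity except a pole of order at most $b_L$ at $a_L$.

For real $s\downarrow a_L$, the lower bound in Proposition~\ref{volume}(1) applies on a translate of $\cC$ and gives
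\[
\mathsf Z_H(s)\gg\int_\cC e^{-(s\lambda-d)\cdot Y}\,dY\gg(s-a_L)^{-b_L}.
\]
For the last inequality, integrate over a simplicial subcone with $b_L$ generators in $\cC_L$. So the order of the pole is exactly $b_L$.

Define $P$ by
\[
B^{a_L}P(\log B)=\operatorname{Res}_{s=a_L}\mathsf Z_H(s)B^s/s.
\]
Bound the indicator of $[0,1]$ above and below by smooth functions on $[0,\infty)$ that differ from it only on $[1-\theta,1+\theta]$. Their Mellin transforms are $1/s+O(\theta)$ near $a_L$, and $O_k(\theta^{-k}|s|^{-k})$ on vertical lines. Mellin inversion and a contour shift show that, for a fixed large $k$, the count differs from $B^{a_L}P(\log B)$ by
\[
O\big(\theta B^{a_L}(\log B)^{b_L}+\theta^{-k}B^{a_L-\delta_1}\big).
\]
Taking $\theta=B^{-\delta_1/(k+1)}$ proves \eqref{asymptotic}.

Finally, let $L=-K_X$ and $s=1+\theta$ with $\theta\downarrow0$. By Proposition~\ref{volume}(1), the function $\mathsf c_{0,\Xi_1}$ is bounded, and $\mathsf c_{\theta d,\Xi_s}=\mathsf c_{0,\Xi_1}+O(\theta)$ uniformly. For $Y$ in the interior of $\cC$, Corollary~\ref{derivative}(b) and Proposition~\ref{volume}(2) give
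\[
\mathsf c_{0,\Xi_1}(Y/\theta)\to\beta(X)\tau(\Xi_1).
\]
For $Y\notin\cC$ the limit is zero. Rescaling \eqref{laplace} and using dominated convergence, we find
\[
\lim_{\theta\downarrow0}\theta^\varrho\,\mathsf Z_H(1+\theta)=\beta(X)\,\tau(e^{-\phi_H})\int_\cC e^{-d\cdot Y}\,dY.
\]
The leading coefficient of $P$ is this limit divided by $(\varrho-1)!$, which is \eqref{peyre}.
\end{proof}

\section{Examples}

In this section $G$ is the $ax+b$ group, with coordinates $(a,b)$.

\begin{example}
Let $\phi\in F[b]$ be irreducible of degree at least two, with a root $\theta$. Blow up $\mathbb P^2\supset\{[a:b:1]\}$ along the $G$-fixed subscheme $a=\phi(b)=0$. The resulting surface is not split. For $\xi\ne0$, the line $a=0$ is not flat. The line at infinity is flat with $u_j=-1$, and the exceptional divisor is flat with $u_j=1$ and $P_j(x)=\xi\theta x$. These two indices are not aligned, because $\theta\notin F$. Over $\QQ$, the sum in Step~6 is a weighted form of \eqref{model}. The summation over $m$ is what lets us avoid any power-saving equidistribution theorem for roots of polynomial congruences.
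\end{example}

\begin{example}
The quartic del Pezzo surface
\[
x_0^2+x_0x_3+x_2x_4=x_1x_3-x_2^2=0
\]
has singularity type $\mathbf A_3+\mathbf A_1$. Its minimal desingularization has Picard rank $6$ and is an equivariant compactification of $G$, with $G$ the complement of the lines; see \cite{DL} and \cite[\S7]{Wang}. The leading term of its point count is due to Derenthal \cite{Der} over $\QQ$, and to Frei and Pieropan \cite{FP} over number fields. For the usual height on $\mathbb P^4(F)$, Theorem~\ref{main} gives $BP(\log B)+O(B^{1-\delta})$ with $\deg P=5$, over every number field.
\end{example}

\begin{example}\label{hirzebruch}
Let $X$ be the Hirzebruch surface of index $k$ over $\QQ$. Use Cox coordinates $x_0,x_1,y_0,y_1$ of degrees $(1,0),(1,0),(k,1),(0,1)$. Put $a=x_1/x_0$ and $b/a=y_0/(y_1x_0^k)$. Right multiplication by $(a',b')$ extends to $X$ as
\[
(x_0,x_1;y_0,y_1)\mapsto\big(x_0,\ a'x_1;\ (y_0+b'y_1x_0^k)/a',\ y_1\big).
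\]
Choose a smooth, positive, even function $\varphi$ on $\RR^2\setminus\{0\}$, homogeneous of degree one, with $\varphi(y,1)=1$ for $|y|\le1$. For primitive integer pairs $(x_0,x_1)$ and $(y_0,y_1)$, put $r=(x_0^2+x_1^2)^{1/2}$ and
\[
H=r^{k+2}\varphi(y_0/r^k,y_1)^2.
\]
This is an anticanonical height with a smooth metric.

Fix $(x_0,x_1)$ with $x_0x_1\ne0$. All points with $y_1=1$ and $|y_0|\le r^k$ lie in $G(\QQ)$ and have the same height $B=r^{k+2}$. So the counting function has jumps of size at least $B^{1-2/(k+2)}$ at arbitrarily large $B$. Since the main term in \eqref{asymptotic} is continuous, we must have $\delta\le2/(k+2)$.
\end{example}

\end{document}
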